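\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dw}{\operatorname{Diff}^{1}_{\omega}(M)}
\newcommand{\HS}{\mathrm{HS}}

\title[Density of rapid mixing]{Rapid mixing is $C^1$-dense among symplectic and volume preserving diffeomorphisms}
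\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every symplectic or volume preserving diffeomorphism of a closed connected manifold of dimension at least two is a $C^1$-limit of mixing ones. The approximating maps are mixing of all orders, their correlations decay faster than any polynomial, and they satisfy the central limit theorem. These properties hold almost surely for an explicit random perturbation, made of Newhouse snakes at infinitely many scales. Finally, we show that the rate cannot be replaced by an exponential one.
\end{abstract}

\section{Introduction}

Mixing is the property that allows a deterministic system to be described statistically. Informally, it says that the distant future is almost independent of the present. To be precise, let $M$ be a closed connected manifold of dimension $d\geq2$, let $\omega$ be a volume form or a symplectic form on $M$, and let $m$ be the associated probability measure. We denote by $\dw$ the space of $C^1$ diffeomorphisms preserving $\omega$. A map $f\in\dw$ is {\it mixing} if the correlations
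$$
C_t(\varphi,\psi)=\int \varphi\cdot\psi\circ f^t\,dm-\int\varphi\,dm\int\psi\,dm
$$
tend to zero for all $\varphi,\psi\in L^2(m)$. It is {\it rapidly mixing} if, for H\"older observables, they do so faster than any power of $t$.

Every closed manifold of dimension at least two carries mixing volume preserving diffeomorphisms; see Katok \cite{Katok} and Dolgopyat and Pesin \cite{DP}. In high regularity they cannot be dense, since KAM theory gives open sets of non ergodic maps.

In this paper we show that they are dense in the $C^1$ topology, with no assumption on the map to be approximated (Theorem \ref{mixing}). We deduce limit theorems (Theorem \ref{clt}) and show that exponential mixing is not dense (Theorem \ref{example}).

\subsection{Density of mixing}
Oxtoby and Ulam \cite{OU} proved that a generic volume preserving homeomorphism is ergodic. The same statement for $C^1$ diffeomorphisms is a conjecture attributed to Katok in \cite{BFP}; see also the questions in \cite{AB,ACW}. Transitivity and topological mixing are $C^1$-generic \cite{BC,ABC,AC}.

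The published measure theoretic results require some hyperbolicity. Avila, Bochi and Wilkinson \cite{ABW} proved generic ergodicity among partially hyperbolic symplectic diffeomorphisms. The strongest general result we know of is the following.

\begin{theorem}[Avila, Crovisier, Wilkinson \cite{ACW}]
A $C^1$-generic volume preserving diffeomorphism with positive metric entropy is weakly mixing.
\end{theorem}

The entropy hypothesis fails for the generic non Anosov surface diffeomorphism \cite{Bochi}. Rates of mixing are known on some open sets of smooth hyperbolic or partially hyperbolic maps. A recent example is the work of Tsujii and Zhang \cite{TZ} on perturbations of time-one maps of Anosov flows.

For $\alpha\in(0,1]$, let $\|\varphi\|_\alpha$ be the sum of the supremum norm and the $\alpha$-H\"older constant of $\varphi:M\to\R$. For $S\geq1$ put
$$
r(S)=\exp\big(-(\log S)^{21/20}\big).
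$$
Our main result is the following.

\begin{mainthm}\label{mixing}
Every nonempty open subset of $\dw$ contains a diffeomorphism $G$ with the following property. For all $k\geq1$ and $\alpha\in(0,1]$ there is $C>0$ such that, if $0=t_0\leq\dots\leq t_k=S$, $S\geq 1$ and $t_{l+1}-t_l\geq S/k$, then
\begin{multline}\label{cluster}
\Big|\int\prod_{i=0}^k\varphi_i\circ G^{t_i}dm-\int\prod_{i\leq l}\varphi_i\circ G^{t_i}dm\int\prod_{i>l}\varphi_i\circ G^{t_i}dm\Big|\\
\leq C\,r(S)\prod_{i=0}^k\|\varphi_i\|_\alpha
\end{multline}
for all $\alpha$-H\"older functions $\varphi_0,\dots,\varphi_k$. In particular, $G$ is rapidly mixing.

More precisely, there are random elements $H$ of $\dw$, arbitrarily $C^1$-close to the identity, such that for each $f\in\dw$ the map $G=H\circ f$ has this property almost surely.
\end{mainthm}

The theorem applies, for instance, near the identity, near an integrable map and near a map with elliptic islands. Mixing is not a $G_\delta$ condition in any evident way, and the proof has to control all large times for one and the same map. The weaker generic statements, including the conjecture above, follow at once.

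\begin{corollary}
The generic element of $\dw$ is weakly mixing.
\end{corollary}

\begin{proof}
Take a countable family of continuous complex functions $\varphi$ which is dense in the unit sphere of the space of $L^2$ functions of zero mean. For each $\varphi$, the set of $f$ such that $|\langle\varphi\circ f^t,\varphi\rangle|<1/2$ for some $t$ is open. It contains every mixing map, so it is dense. If $f$ has a unit eigenfunction $u$ of zero mean and $\|\varphi-u\|_2<1/4$, then $f$ is not in this set.
\end{proof}

Our maps $G$ are only $C^1$, and we do not estimate their entropy.

\begin{question}
Is $H\circ f$ almost surely Bernoulli? Does Theorem \ref{mixing} hold in the $C^{1+\alpha}$ topology for small $\alpha$?
\end{question}

\subsection{Statistical properties}
Estimate (\ref{cluster}) gives more than the decay of correlations.

\begin{mainthm}\label{clt}
Every $G$ as in Theorem \ref{mixing} is mixing of all orders and has absolutely continuous spectrum on the functions of zero mean. For every H\"older $\varphi$ of zero mean, $T^{-1/2}\sum_{t<T}\varphi\circ G^t$ converges in law to the centered Gaussian of variance $\sum_{t\in\Z}C_t(\varphi,\varphi)\geq0$.
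\end{mainthm}

We say that $f$ is {\it exponentially mixing} if there are $\alpha,\lambda,C>0$ such that $|C_t(\varphi,\psi)|\leq Ce^{-\lambda t}\|\varphi\|_\alpha\|\psi\|_\alpha$ for all $t\geq0$. A simple obstruction, probably known to experts, shows that Theorem \ref{mixing} fails for this notion.

\begin{mainthm}\label{example}
If $\omega$ is symplectic, there is a nonempty open subset of $\dw$ which contains no exponentially mixing map. If $d=2$, it can be taken dense in the complement of the closure of the Anosov diffeomorphisms.
\end{mainthm}

\subsection{Snake perturbations}
Our starting point is the perturbation used by Catalan and Tahzibi \cite{CT}, after Newhouse \cite{N2}, to bound the topological entropy of symplectic maps from below; see also \cite{BCF}. A shear with $N$ oscillations of height $\delta/N$ is $\delta$-small in the $C^1$ topology for every $N$. It can be made symplectic in any dimension, and the dynamics magnifies its oscillations in a time of order $\log N$.

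In \cite{CT} one such snake is placed at a homoclinic tangency, and it produces a horseshoe. Here we cover the whole manifold with snakes of random slopes, at infinitely many scales. Until an orbit meets the same oscillation twice, the snakes act on it as independent noise. They then separate nearby points, whether or not $f$ has any hyperbolicity. This leaves room for only a small number of almost invariant sets. A resampling argument shows that there are none.

Several other ideas are borrowed. The use of the two-point motion is standard for maps drawn independently at each time \cite{DKK,BBP,DD}, whereas our map is drawn only once. Perturbing an orbit at an isolated point to control its returns is in the spirit of Kaloshin and Hunt \cite{KH}. Lemma \ref{leverage} is an analogue of the bound on the sum of effective resistances in a graph \cite{SS}. The last step is Cheeger's argument \cite{LS}. The proof of Theorem \ref{mixing} uses no result from these papers.

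The paper is organized as follows. In Section 2 we define the random perturbation and estimate the recurrence of its orbits. In Section 3 we state a main technical proposition (Proposition \ref{main}) and deduce Theorems \ref{mixing} and \ref{clt}. That proposition is proved in Section 4. Section 5 contains the proof of Theorem \ref{example}.

\section{Random snakes and recurrence}

\subsection{Preliminary definitions}
We embed $M$ in a Euclidean space. We write $\dist$ for the induced Riemannian distance and $B(x,r)$ for its balls. The ball of radius $r$ about $0\in\R^d$ is $\sB_r$. For a $C^1$ map $\Phi:M\to M$, let
$$
|\Phi|=\sup_x|\Phi(x)-x|+\sup_{|v|=1}|D\Phi\, v-v|.
$$
Then $1+|\Phi\circ\Psi|\leq(1+|\Phi|)(1+|\Psi|)$, and a diffeomorphism with $|\Phi|\leq1/2$ is $2$-bi-Lipschitz.

Let $\omega_0$ be the standard form on $\R^d$. In the symplectic case, $\omega_0=dz_1\wedge dz_2+dz_3\wedge dz_4+\cdots$. Fix a finite atlas of charts in which $\omega=\omega_0$. By rescaling these charts we find $j_0\geq1$ and $C_1$ with the following property. For $p\in M$ and $\rho\leq2^{-j_0}$ there is a rescaled chart $\psi:\sB_4\to M$ with $\psi(0)=p$ and
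\begin{equation}\label{chart}
4\rho|z-z'|\leq\dist(\psi z,\psi z')\leq C_1\rho|z-z'|.
\end{equation}
In particular $\psi(\sB_1)\supset B(p,4\rho)$. Also $\psi^*m$ is Lebesgue measure times a constant comparable to $\rho^d$.

Let $X$ be one of the fields $\partial_1,\dots,\partial_d,z_2\partial_1,z_1\partial_2$. Cutting off a primitive of $i_X\omega_0$, we get a field $\tilde X$ which preserves $\omega_0$, has compact support in $\sB_4$ and equals $X$ on $\sB_3$. Let $\theta_\tau$ be the time-one map of $\sum\tau_i\tilde\partial_i$. Let $\theta^+_a$ and $\theta_a^-$ be the time-$a$ maps of the last two fields. For small $\tau$ and $a$, these maps coincide on $\sB_{5/2}$ with the translation by $\tau$ and with the linear shears
$$
U_+z=z+az_2e_1,\qquad U_-z=z+az_1e_2 .
$$

\subsection{The random perturbation}
Fix a small $\eps>0$. For $j\geq j_0$ let $\rho_j=2^{-j}$. Choose a maximal $\rho_j$-separated set of {\it centers} in $M$, and for each center a chart as in (\ref{chart}).

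A {\it gate} $\gamma$ of scale $\rho_j$ consists of one of these charts $\psi_\gamma$ and a random map $\Phi_\gamma=\psi_\gamma\theta\psi_\gamma^{-1}$, extended by the identity outside $B_\gamma=\psi_\gamma(\sB_4)$. There are two kinds of gates.
\begin{itemize}
\item For every $j\geq j_0$, each center carries a {\it slide}. Here $\theta=\theta_\tau$, with $\tau$ uniform in $[-a,a]^d$ and $a=\eps j^{-2}$.
\item If $j\geq j_0$ is a tenth power, each center also carries a {\it snake gate}, with $a=\eps j^{-1/5}$. Here $\theta$ is the identity, $\theta_a^+$, $\theta_a^-$ or $\theta_\tau$, each with probability $1/4$, and $\tau$ is uniform in $[-2a,2a]^d$.
\end{itemize}
We call $a$ the {\it amplitude}. All gates are independent. A {\it layer} is the composition, in a fixed order, of all gates of one kind and one scale. We apply the layers in the order of increasing $j$, with the snake layer first when there are two layers of the same scale.

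\begin{lemma}\label{size}
There is $N_0$ such that, if $\eps$ is small in terms of $M$, the following holds for all values of the gates.
\begin{itemize}
\item[a)] While it crosses a layer of scale $\rho$, a point stays within $\rho/4$ of its initial position and meets at most $N_0$ of the sets $B_\gamma$.
\item[b)] Any finite or infinite composition $\Phi$ of consecutive gates belongs to $\dw$ and satisfies $|\Phi|\leq C\eps\leq1/2$, with $C$ independent of $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
A ball of radius $\rho$ meets at most $N_0$ of the sets $B_\gamma$ of the layer. Each gate moves points by at most $Ca\rho$ and has $|\Phi_\gamma|\leq Ca$. If $CN_0a<1/4$, item a) follows by induction along the layer. Hence any part of the layer has size at most $C'a$.

The amplitudes are summable, with sum at most $2\eps\sum k^{-2}$. So the compositions are Cauchy in $C^1$ and have size $O(\eps)$. Their limits are onto, are $2$-bi-Lipschitz and preserve $\omega$.
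\end{proof}

Let $H$ be the composition of all layers. From now on we fix $f\in\dw$ and put $G=H\circ f$. The map $G$ is in any prescribed neighborhood of $f$ if $\eps$ is small. The letters $C,c$ denote positive constants which depend only on $M,\omega,f,\eps$ and may change from line to line.

\subsection{Noisy orbits}
Let $J$ be a large integer, and put
$$
s=2^{-J},\qquad n=\lfloor J^{3/2}\rfloor,\qquad\Theta=\exp(J^{9/10}).
$$
For large $J$, any fixed power of $J$ is less than $\Theta$, and any fixed power of $\Theta$ is $s^{-o(1)}$.

The gates with $j<J$ are called {\it frozen}, and their values form the {\it environment} $\be$. We write $G=\xi\circ g$, where $g$ is $f$ followed by the frozen layers and $\xi$ is the composition of the remaining layers. By Lemma \ref{size}, $\xi$ moves points by at most $s$.

Let $(\xi_t)_{t\in\Z}$ be independent copies of $\xi$, the {\it noises}. Let $x_0$ be an independent point with law $m$. The {\it noisy orbit} is defined by
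$$
x_{t+1}=\xi_t(g(x_t)),\qquad t\in\Z.
$$
Since all these maps preserve $m$, each $x_t$ has law $m$ and is independent of $\be$ and of the noises. Given $\be$, the orbit is a stationary Markov chain. We denote its law by $\PP_\be$ and its operator by $\cP u(x)=\EE_\be[u(x_1)\mid x_0=x]$. This is a contraction of $L^2(m)$ and of $L^\infty(m)$. The symbols $\PP$ and $\EE$ include the average over $\be$.

{\it Step $t$} is the passage from $x_t$ to $x_{t+1}$. A step {\it uses} the gate $\gamma$ if the moving point is in $B_\gamma$ when $\gamma$ is applied. The following facts hold for some constants $L\geq2$ and $C_2\geq1$.

\begin{itemize}
\item[(P1)] Whether a step uses $\gamma$ can be read from its initial point and the preceding gates. It can also be read from its final point and the following gates. A step which does not use $\gamma$ is not affected by $\Phi_\gamma$.

\item[(P2)] Two steps starting at $x$ and $y$, with arbitrary noises, end at distance at most $L\dist(x,y)+2s$. If they use a common gate of scale $\rho$, then $\dist(x,y)\leq C_2\max(\rho,s)$.

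\item[(P3)] Let $j_0\leq j\leq J$, and consider a step starting at $x$. Let $\gamma(x,j)$ be the first slide of scale $\rho_j$ whose center is within $\rho_j$ of the position where the point enters that layer. The step uses this gate. Given the other gates, the position just after it has density at most $CJ^{2d}\rho_j^{-d}$ with respect to $m$. The same bound holds for its image under any $m$-preserving map that does not depend on this gate.
\end{itemize}

Indeed, (P1) holds because $\Phi_\gamma$ preserves $B_\gamma$, and (P2) follows from Lemma \ref{size}. In (P3) the point lies in $\psi_\gamma(\sB_1)$, where the slide is a uniform translation. Taking $j=J$, we see that $\cP$ has a kernel bounded by $CJ^{2d}s^{-d}$.

The next lemma compares gates that are drawn once with gates that are drawn again at each time. A {\it move} is one step applied to one point, or to each point of a pair. In the second case the two steps count as a single use of any gate they share.

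\begin{lemma}\label{fresh}
Consider finitely many successive moves and a set $\mathcal G$ of gates. In a first model the gates of $\mathcal G$ are drawn once. In a second model they are drawn independently for each move. Let $E$ be the event that no gate of $\mathcal G$ is used by two different moves. Then the laws of the trajectories in the two models have the same restriction to $E$.
\end{lemma}

\begin{proof}
Draw the gates of $\mathcal G$ once. In each move, keep these values for the gates not used by earlier moves, and take new independent values for the others. Whether a gate is used is decided before its value is read. So, conditionally on the past, the unused gates are still independent and have their original laws. Thus we have realized the second model. It agrees with the first one until a gate is used again.
\end{proof}

\subsection{Recurrence of noisy orbits}
We put
$$
\iota=\min_{0\leq t<t'\leq n}\dist(x_t,x_{t'}).
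$$

\begin{proposition}\label{recurrence}
For large $J$ and every $r\geq s$, we have $\PP(\iota\leq r)\leq\Theta r^d$.
\end{proposition}

\begin{proof}
Let $K=\max(4LC_2,2^{j_0})$, $R_0=1$ and
$$
R_t=\max\big(2Ks,\ \min\{1,\dist(x_1,x_0),\dots,\dist(x_t,x_0)\}\big).
$$
We first show that, for all $r>0$,
\begin{equation}\label{record}
\PP(R_{t+1}\leq r\mid x_0,\dots,x_t)\leq CJ^{2d}(r/R_t)^d .
\end{equation}
We may assume that $2Ks\leq r<R_t/2$. Then $\dist(x_i,x_0)\geq R_t$ for $1\leq i\leq t$.

Suppose that $\dist(x_i,x_t)\leq R_t/4L$ for some $i<t$. By (P2), $x_{t+1}$ is within $R_t/2$ of $x_{i+1}$. Hence $R_{t+1}>r$.

Otherwise, choose $j$ with $R_t/2K<\rho_j\leq R_t/K$, so that $j_0\leq j<J$. By (P2), the gate $\gamma(x_t,j)$ is not used by steps $0,\dots,t-1$. Thus, for each gate $\gamma$, the event that we are in this case with $\gamma(x_t,j)=\gamma$ does not depend on $\Phi_\gamma$. On that event, neither do $x_0,\dots,x_t$. Integrating first over $\Phi_\gamma$ and applying (P3), we get (\ref{record}).

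Since $1\leq R_t/R_{t+1}\leq1/s$, integration of (\ref{record}) gives
\begin{equation}\label{moment}
\EE\big[(R_t/R_{t+1})^d\mid x_0,\dots,x_t\big]\leq CJ^{2d+1}.
\end{equation}

We now show that this estimate is needed at only a few times. Let $q=\lceil\sqrt n\rceil$ and $\Lambda=4L^q$. Call $t$ a {\it deep record} if $R_t<R_{t-1}$ and $R_t<R_q/\Lambda$. Suppose that $t<t'$ are deep records with $p=t'-t\leq q$. Both $x_t$ and $x_{t'}$ are within $R_t$ of $x_0$. Applying (P2) $p$ times, we obtain
$$
\dist(x_p,x_0)\leq\dist(x_p,x_{t'})+R_t\leq L^q(R_t+2s)+R_t\leq\Lambda R_t<R_q .
$$
This contradicts the definition of $R_q$, because $R_q>2Ks$.

Consequently, the set $I$ formed by $1,\dots,q$ and by the deep records in $[1,n]$ has at most $2q+1$ elements. The product of the ratios $R_{t-1}/R_t$ over $t\in[1,n]\setminus I$ is at most $\Lambda$. We sum over all possible sets $I$, and use (\ref{moment}) for each of them:
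$$
\EE R_n^{-d}\leq\Lambda^d\big((n+1)CJ^{2d+1}\big)^{2q+1}\leq\exp(CJ^{3/4}\log J).
$$
By stationarity, $\PP(\iota\leq r)\leq n\,\PP(R_n\leq2Kr)$. Markov's inequality ends the proof.
\end{proof}

\section{Decay of correlations}

We now state the main proposition and deduce Theorems \ref{mixing} and \ref{clt}. Its proof occupies the next section. We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm.

\begin{proposition}[Main Technical Proposition]\label{main}
There is $A>0$ such that, almost surely, the following holds for all large $J$.
\begin{itemize}
\item[a)] $\|\cP^n\|_\HS^2\leq\Theta^A$.
\item[b)] $\PP_\be(\iota\leq C_2s)\leq\Theta^As^d$.
\item[c)] For every Borel function $u:M\to[-1,1]$ and every $t\geq\Theta^A$,
$$
\Big\|\cP^tu-\int u\,dm\Big\|_2\leq s^{1/2}.
$$
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{mixing}}
It is enough to treat a fixed $k$. In this subsection the constants may also depend on $k$ and $\alpha$. Put $S_J=\exp((J+1)^{10/11})$, which is $s^{-o(1)}$. For times $0\leq t_0\leq\dots\leq t_k\leq S_J$ and bounded functions $\varphi_i$, we compare
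$$
Z=\int\prod_i\varphi_i\circ G^{t_i}\,dm\qquad\text{and}\qquad Z^*=\EE_\be\prod_i\varphi_i(x_{t_i}).
$$

\medskip
{\bf Claim.} {\it Let $J$ be large and let $\be$ satisfy a) and b). If $|\varphi_i|\leq1$ for all $i$, then $\EE[(Z-Z^*)^2\mid\be]\leq Cs^{3/4}$.}
\medskip

Take two noisy orbits $(x_t)$ and $(y_t)$ which are independent given $\be$. We estimate the probability that two different steps, among the first $S_J$ steps of these orbits, use a common non frozen gate. By (P2), their initial points would be within $C_2s$ of each other. There are three cases.

For $1\leq t\leq n$, item b) bounds $\PP_\be(\dist(x_0,x_t)\leq C_2s)$ by $\Theta^As^d$. For $t>n$, the Cauchy--Schwarz inequality and item a) bound it by
$$
C\|\cP^t\|_\HS\,s^{d/2}\leq C\Theta^As^{d/2}.
$$
Finally, $\PP_\be(\dist(x_t,y_{t'})\leq C_2s)\leq Cs^d$ for all $t,t'$, by independence. Since $d\geq2$, the total probability is at most $CS_J^2\Theta^As\leq s^{3/4}$.

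Now $Z^2$ is an integral over two independent initial points, iterated by the same map $G$. We apply Lemma \ref{fresh} to the non frozen gates. It shows that $\EE[Z\mid\be]$ and $\EE[Z^2\mid\be]$ differ from $Z^*$ and $(Z^*)^2$, respectively, by at most $2s^{3/4}$. This proves the claim.

\medskip
Let $\kappa=1/(20d(k+1))$. Fix a partition of $M$ into at most $Cs^{-d\kappa}$ Borel sets of diameter at most $s^\kappa$. There are at most $Cs^{-1/20}$ ways of choosing $\varphi_0,\dots,\varphi_k$ among their indicator functions, and $s^{-o(1)}$ ways of choosing the times. For each choice, the event that a) and b) hold and $|Z-Z^*|>s^{1/4}$ has probability at most $Cs^{1/4}$.

These probabilities are summable over all choices and all $J$. By the Borel--Cantelli lemma and Proposition \ref{main}, almost surely $|Z-Z^*|\leq s^{1/4}$ for all choices and all large $J$.

A function with $\|\varphi\|_\alpha\leq1$ is uniformly within $s^{\kappa\alpha}$ of a function bounded by $1$ and constant on the sets of the partition. By multilinearity, for all large $J$,
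\begin{equation}\label{compare}
|Z-Z^*|\leq C(s^{\kappa\alpha}+s^{1/5})\qquad\text{whenever all }\|\varphi_i\|_\alpha\leq1 .
\end{equation}

Now let $S$ be large, let the times be as in the theorem, and choose $J=\lfloor(\log S)^{11/10}\rfloor$. Then $S\leq S_J$, and
$$
\Theta^A\leq\exp\big(A(\log S)^{99/100}\big)\leq S/k\leq t_{l+1}-t_l .
$$
Let $u(x)$ be the expectation of $\prod_{i>l}\varphi_i(x_{t_i})$ under $\PP_\be$, given $x_{t_{l+1}}=x$. The Markov property gives
$$
Z^*=\EE_\be\Big[\prod_{i\leq l}\varphi_i(x_{t_i})\cdot(\cP^{t_{l+1}-t_l}u)(x_{t_l})\Big].
$$
By item c), $Z^*$ is within $s^{1/2}$ of $\EE_\be\prod_{i\leq l}\varphi_i(x_{t_i})\cdot\EE_\be\prod_{i>l}\varphi_i(x_{t_i})$.

We apply (\ref{compare}) to $Z^*$ and to each of these two factors, replacing the missing functions by $1$. The left side of (\ref{cluster}) is then at most $Cs^c$. Since $s^c=2^{-cJ}$, this is less than $r(S)$ for large $S$. The remaining values of $S$ are absorbed in the constant of the theorem, which may depend on $G$. \hfill$\square$

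\subsection{Proof of Theorem \ref{clt}}
Among times $t_0\leq\dots\leq t_k$ of span $S$, the largest gap is at least $S/k$. Splitting there and using induction on $k$, we get mixing of all orders for H\"older functions, and hence for bounded functions by density.

A H\"older function of zero mean has summable correlations. So its spectral measure has a continuous density. These functions are dense among the $L^2$ functions of zero mean, which gives the statement on the spectrum.

For the limit theorem we use the classical method of cumulants, as in \cite{BG}. The joint cumulant of $\varphi\circ G^{t_0},\dots,\varphi\circ G^{t_k}$ is a polynomial in the mixed moments of subfamilies. It would vanish if the variables on the two sides of the largest gap were independent. By (\ref{cluster}), with some functions equal to $1$, each mixed moment factorizes across this gap up to an error $O(r(S))$. So the joint cumulant is $O(r(S))$.

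Since $\sum_SS^kr(S)<\infty$, every cumulant of $\sum_{t<T}\varphi\circ G^t$ is $O(T)$. After normalization by $T^{-1/2}$, the cumulants of order at least three tend to zero. The variance tends to $\sum_tC_t(\varphi,\varphi)$. The method of moments concludes the proof. \hfill$\square$

\section{Snakes and resampling: proof of Proposition \ref{main}}

Throughout this section $J$ is large. The proof has three steps, of which the first two are the main ones.

\begin{itemize}
\item[Step 1-] The snakes spread the noise. We prove that
\begin{equation}\label{hs}
\EE\|\cP^n\|^2_\HS\leq\Theta^C .
\end{equation}
The bound given by the noise alone is of order $s^{-d}$.

\item[Step 2-] We redraw one slide at a time, and deduce from (\ref{hs}) that almost invariant sets are almost trivial.

\item[Step 3-] We turn this into the decay of $\cP^t$.
\end{itemize}

\medskip
{\it Proof of Step 1:} The next lemma is where we use the slopes of the snakes.

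\begin{lemma}\label{snake}
Let $h$ be a snake layer of scale $\rho$ and amplitude $a$. If $F\in L^2(M\times M)$ vanishes where $\dist(x,y)>\rho$, then
$$
\|\EE\,F\circ(h\times h)\|_2^2\leq(1-ca^2)\|F\|_2^2 .
$$
\end{lemma}

\begin{proof}
Let $h'$ be an independent copy of $h$. Then
$$
\mathcal D:=\|F\|_2^2-\|\EE\,F\circ(h\times h)\|_2^2=\tfrac12\EE\|F\circ(h\times h)-F\circ(h'\times h')\|_2^2 .
$$
Fix a gate $\gamma$ of the layer. Consider the event that all gates meeting $B_\gamma$ are the identity in $h$ and in $h'$, except possibly $\gamma$ in $h$. It has probability at least $c$ and is independent of $\Phi_\gamma$. On it, $h=\Phi_\gamma$ and $h'$ is the identity on $B_\gamma$. The sets $B_\gamma$ have bounded overlap, so
\begin{equation}\label{local}
\mathcal D\geq c\sum_\gamma\EE\int_{B_\gamma\times B_\gamma}|F\circ(\Phi_\gamma\times\Phi_\gamma)-F|^2 .
\end{equation}

Denote the term of $\gamma$ in this sum, with the integral computed in the chart $\psi_\gamma$, by $\eta^2$. Put $F_\gamma(z,v)=F(\psi_\gamma z,\psi_\gamma(z+v))$ for $z\in\sB_3$ and $|v|\leq1$. By (\ref{chart}) it vanishes for $|v|>1/4$, and we extend it by zero to all $v\in\R^d$. The gate is affine on $\sB_{5/2}$. So, with norms in $L^2(\sB_2\times\R^d)$ and $\tau$ uniform in $[-2a,2a]^d$,
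\begin{gather}
\EE\|F_\gamma(z+\tau,v)-F_\gamma(z,v)\|^2\leq4\eta^2,\label{trans}\\
\|F_\gamma(U_\pm z,U_\pm v)-F_\gamma(z,v)\|^2\leq4\eta^2.\label{shear}
\end{gather}

For $z\in\sB_1$ and $\tau\in[-a,a]^d$, the point $z+\tau$ is a translate of both $z$ and $U_\pm^{-1}z$ by vectors of $[-2a,2a]^d$. We average over these $\tau$ and use (\ref{trans}) twice. This shows that $F_\gamma(U_\pm^{-1}z,v)-F_\gamma(z,v)$ has norm at most $C\eta$ in $L^2(\sB_1\times\R^d)$. Together with (\ref{shear}), it gives
\begin{equation}\label{fiber}
\int_{\sB_1}\int_{\R^d}|F_\gamma(z,U_\pm v)-F_\gamma(z,v)|^2\,dv\,dz\leq C\eta^2 .
\end{equation}

Now let $u\in L^2(\R^d)$, $\delta=\max_\pm\|u\circ U_\pm-u\|_2$ and $p=\lceil2/a\rceil$. The cone $\mathcal C=\{|v_1|<|v_2|\}$ and its images under $U_+^p$ and $U_+^{2p}$ are pairwise disjoint. One of them carries at most a third of $\|u\|_2^2$. Hence
$$
\|u\one_{\mathcal C}\|_2\leq\|u\|_2/\sqrt3+2p\delta .
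$$
Using $U_-$, the same bound holds for the cone $\{|v_2|<|v_1|\}$. The two cones cover $\R^d$ up to a null set, and $2/3<1$. So $\|u\|_2\leq C\delta/a$.

We apply this to $u=F_\gamma(z,\cdot)$. By (\ref{fiber}), the integral of $F_\gamma^2$ over $\sB_1\times\R^d$ is at most $C\eta^2/a^2$. Every $x\in M$ lies in some $\psi_\gamma(\sB_1)$. Summing over $\gamma$ and using (\ref{local}), we get $\|F\|_2^2\leq C\mathcal D/a^2$.
\end{proof}

We now prove (\ref{hs}). Let $K=8(L+C_2)$. Let $\varrho_1>\dots>\varrho_p$ be those scales of snake layers that are at least $Ks$, and put $\varrho_{p+1}=s$. Consecutive tenth powers near or below $J$ differ by at most $CJ^{9/10}$. Thus $\varrho_i/\varrho_{i+1}\leq\Theta^C$.

We say that $(x_0,\dots,x_n)$ has {\it class} $i\leq p$ if $i$ is the smallest index with $\iota>K\varrho_i$. It has class $p+1$ if there is no such index. By Proposition \ref{recurrence},
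\begin{equation}\label{class}
\PP(\text{class }i)\leq\Theta^C\varrho_i^d,\qquad 1\leq i\leq p+1 .
\end{equation}

Given $\be$, let $k_i$ be the density, with respect to $m\times m$, of the law of $(x_0,x_n)$ restricted to class $i$. The kernel of $\cP^n$ is $\sum k_i$, and there are at most $J$ terms. So it suffices to show that $\EE\|k_i\|_2^2\leq\Theta^C$ for each $i$. For $i=p+1$ this follows from (\ref{class}) and the bound $k_i\leq CJ^{2d}s^{-d}$.

Fix $i\leq p$ and put $\rho=\varrho_i$. Let $(y_t)$ be a second noisy orbit with $y_0=x_0$, the same environment and independent noises $\xi_t'$. For $r>0$ let
$$
X_r=\one\{\text{both orbits have class }i\}\cdot\frac{\one\{y_n\in B(x_n,r)\}}{m(B(x_n,r))}.
$$
Lebesgue's differentiation theorem and Fatou's lemma give
$$
\EE\|k_i\|_2^2\leq\liminf_{r\to0}\EE X_r .
$$
Call a pair of points {\it close} if their distance is at most $\rho/4$. We split $\EE X_r$ into two parts.

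\medskip
{\it First case: $(x_t,y_t)$ is close for all $t\leq n-1$.}
We drop the condition on the class of $(y_t)$ and integrate over $\xi'_{n-1}$. This part of $\EE X_r$ is then at most $CJ^{2d}s^{-d}$ times the probability that the pair stays close and $(x_t)$ has class $i$.

On this event, no snake gate of scale $\rho$ is used at two different times $t,t'\leq n-2$, by either orbit. Otherwise (P2) would give $\dist(x_t,x_{t'})\leq C_2\rho+\rho/2<K\rho$. By Lemma \ref{fresh}, we may therefore bound the probability by that of staying close in the model where this snake layer is replaced, at time $t$, by an independent copy $h_t$ common to both orbits.

In that model, fix the other frozen gates and the noises with $t\geq1$. The pair evolves by
$$
(x,y)\mapsto(\xi_tWh_tVx,\ \xi'_tWh_tVy),
$$
where $V$ and $W$ preserve $m$ and $W$ is $2$-bi-Lipschitz. Let $F_t(x,y)$ be the probability of being close at times $t,\dots,n-1$, starting from $(x,y)$ at time $t$.

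The function $F_{t+1}\circ(\xi_tW\times\xi_t'W)$ vanishes on pairs at distance greater than $2(\rho/4+2s)$, and this number is at most $\rho$. By Lemma \ref{snake},
$$
\|F_t\|_2^2\leq(1-ca^2)\|F_{t+1}\|_2^2,\qquad\text{with } a\geq\eps J^{-1/5}.
$$
Hence $\|F_1\|_2\leq\exp(-cJ^{11/10})$. The pair $(x_1,y_1)$ has density at most $CJ^{2d}s^{-d}$ and is independent of the $h_t$ with $t\geq1$. So the first case contributes at most
$$
CJ^{4d}s^{-2d}\exp(-cJ^{11/10})\leq1 .
$$

\medskip
{\it Second case: there is a first time $t\leq n-1$ at which the pair is not close.}
Then $t\geq1$ and $\rho/4<\dist(x_t,y_t)\leq L\rho$. Choose $j$ with $\rho/8C_2<\rho_j\leq\rho/4C_2$, so that $j_0\leq j<J$. Let $\gamma=\gamma(y_t,j)$.

If both orbits have class $i$, then $y_t$ is at distance greater than $\rho/4$ from all of $x_0,\dots,x_n$ and from all $y_{t'}$ with $t'\leq n$, $t'\neq t$. By (P2), step $t$ of $(y_t)$ is the only one, among the first $n$ steps of both orbits, that uses $\gamma$.

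For a fixed time $t$ and a fixed gate $\gamma$, let $E_{t,\gamma}$ be the following event:
\begin{itemize}
\item $(x_0,\dots,x_n)$ has class $i$, and none of its steps uses $\gamma$;
\item $t$ is the first time at which the pair is not close, and $\gamma(y_t,j)=\gamma$;
\item steps $0,\dots,t-1$ of the second orbit do not use $\gamma$.
\end{itemize}
These events are disjoint. The event $E_{t,\gamma}$ does not depend on $\Phi_\gamma$. On it, neither does $x_n$, nor the position $z$ of the second orbit just before $\gamma$ in step $t$.

Let $\Psi$ be the map that carries the second orbit from just after that gate to time $n$, with $\gamma$ deleted from all later steps. It preserves $m$ and does not depend on $\Phi_\gamma$. On $E_{t,\gamma}\cap\{X_r\neq0\}$ we have $y_n=\Psi(\Phi_\gamma z)$. Integrating first over $\Phi_\gamma$, we get from (P3)
$$
\EE[X_r\one_{E_{t,\gamma}}]\leq CJ^{2d}\rho^{-d}\,\PP(E_{t,\gamma}).
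$$
We sum over $t$ and $\gamma$ and use (\ref{class}). The second case contributes at most $\Theta^C$. This proves (\ref{hs}).

\bigskip
{\it Proof of Step 2:} Let $\mathbf A=(A_{-n},\dots,A_{n+1})$ be a sequence of Borel sets. Put
$$
\Delta_t=\one_{A_{t+1}}(x_{t+1})-\one_{A_t}(x_t),\qquad
\delta(\mathbf A)=\sum_{t=-n}^n\PP_\be(\Delta_t\neq0).
$$
We say that step $t$ is a {\it jump} if $\Delta_t\neq0$. For a set $A$ let $\mu(A)=\min(m(A),1-m(A))$. Our goal is the following inequality.

\begin{proposition}\label{expansion}
There is $C$ such that, for $\be$ outside a set of probability at most $J/\Theta$, every sequence $\mathbf A$ satisfies
$$
\mu(A_0)\leq\Theta^C\big(\delta(\mathbf A)+s^d\big).
$$
\end{proposition}

The idea is as follows. If $A_0$ is almost invariant, its boundary crosses many slides. Redrawing any one of them turns that slide into a bottleneck. Redrawing does not change the law of the environment. But (\ref{hs}) allows only a few bottlenecks.

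We need three lemmas. The first is a standard form of the isoperimetric inequality. For $b\leq2^{-j_0}$, let
$$
\partial_b(A)=b^{-d}\iint_{\dist(x,y)\leq b}|\one_A(x)-\one_A(y)|\,dm\,dm .
$$

\begin{lemma}\label{iso}
If $Y\geq1$ and $\partial_b(A)\leq Yb^d$, then $\mu(A)\leq CY^2b^d$.
\end{lemma}

\begin{proof}
Average $\one_A$ with a smooth probability kernel supported in $\{\dist\leq b\}$, of size $O(b^{-d})$ and gradient $O(b^{-d-1})$. We obtain $u$ with
$$
\|u-\one_A\|_1\leq C\partial_b(A),\qquad\|\nabla u\|_1\leq C\partial_b(A)/b .
$$
If $\|u-\one_A\|_1\geq\mu(A)/6$, we are done. Otherwise, both $\{u\leq1/3\}$ and $\{u\geq2/3\}$ have measure at least $\mu(A)/2$. The coarea formula and the isoperimetric inequality on the closed connected manifold $M$ give $\mu(A)^{(d-1)/d}\leq CYb^{d-1}$. Since $d/(d-1)\leq2$, the lemma follows.
\end{proof}

Fix a frozen layer of slides, of scale $b$ and amplitude $a\geq\eps J^{-2}$. Until the end of this step, $\gamma$ ranges over this layer. Let $I_\gamma$ be the indicator of the event that step $0$ uses $\gamma$. Given $\be$, it is a function of $x_0$. We have $\sum_\gamma I_\gamma\leq N_0$ and $\EE_\be I_\gamma=m(B_\gamma)\leq Cb^d$.

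Let $\cW\subset L^2(\PP_\be)$ be the space of the variables $u(x_{n+1})-w(x_{-n})$ with $u,w\in L^2(m)$. Let $\Pi$ be the conditional expectation given $(x_0,x_1)$. We measure how much of a bottleneck $\gamma$ is by
$$
\ell_\gamma(\be)=\sup\big\{\EE_\be[I_\gamma(\Pi Z)^2]:\ Z\in\cW,\ \EE_\be Z^2\leq1\big\}.
$$
This is a measurable function of $\be$, since $u$ and $w$ may be restricted to a countable dense set.

\begin{lemma}\label{leverage}
For every $\be$, we have $\sum_\gamma\ell_\gamma(\be)\leq8N_0\|\cP^n\|_\HS^2$.
\end{lemma}

\begin{proof}
Put $D=\|\cP^n\|^2_\HS$. Let $V$ be the span of the eigenvectors of $(\cP^n)^*\cP^n$ with eigenvalue greater than $1/4$. Then $\dim V\leq4D$. Let $\cW_0\subset\cW$ be the subspace defined by $u\perp V$. For $Z=u(x_{n+1})-w(x_{-n})$ with $u\perp V$, we have $\|\cP^{2n+1}u\|_2\leq\|u\|_2/2$, so
$$
\EE_\be Z^2=\|u\|_2^2+\|w\|_2^2-2\langle w,\cP^{2n+1}u\rangle\geq\tfrac12(\|u\|_2^2+\|w\|_2^2).
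$$
Thus $\cW_0$ is closed. It has codimension at most $4D$ in $\cW$.

By the Markov property, $\Pi Z=(\cP^nu)(x_1)-((\cP^*)^nw)(x_0)$. As an operator acting on the pair $(u,w)$, this has squared Hilbert--Schmidt norm at most $2D$. Hence $\|\Pi|_{\cW_0}\|_\HS^2\leq4D$. Since $\|\Pi\|\leq1$, we get $\|\Pi|_\cW\|^2_\HS\leq8D$. Finally,
$$
\sum_\gamma\ell_\gamma\leq\sum_\gamma\|I_\gamma\Pi|_\cW\|_\HS^2\leq N_0\|\Pi|_\cW\|_\HS^2 .\qedhere
$$
\end{proof}

Given $\be$ and $\gamma$, let $\be^\gamma$ be the environment obtained by redrawing $\gamma$. Let $\EE'$ denote the average over the new value. Write $\tilde A$ for the image of $A_0$ under $f$ followed by the layers that precede our layer. Note that $m(\tilde A)=m(A_0)$.

\begin{lemma}\label{redraw}
For all $\be$ and $\mathbf A$,
$$
\sum_\gamma\EE'\,\PP_{\be^\gamma}(I_\gamma=1,\ \Delta_0\neq0)\geq ca\,\partial_b(\tilde A)-N_0\delta(\mathbf A).
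$$
\end{lemma}

\begin{proof}
Write step $0$ as $x_1=\xi_0W\Phi_\gamma Vx_0$. Put $A^\gamma=V(A_0)$ and $A^*=(\xi_0W)^{-1}(A_1)$. Let $\Phi'_\gamma$ be the new value of the gate. The probability of $\{I_\gamma=1,\Delta_0\neq0\}$ under $\PP_\be$ is the average over $\xi_0$ of
$$
m\{z\in B_\gamma:\one_{A^\gamma}(z)\neq\one_{A^*}(\Phi_\gamma z)\}.
$$
Under $\PP_{\be^\gamma}$ it is the same expression with $\Phi'_\gamma$. By the triangle inequality, the sum of these two probabilities is at least
\begin{equation}\label{moved}
m\{z\in B_\gamma:\one_{A^\gamma}(z)\neq\one_{A^\gamma}(\Phi_\gamma^{-1}\Phi_\gamma'z)\}.
\end{equation}
The probabilities under $\PP_\be$ add up to at most $N_0\delta(\mathbf A)$. It remains to bound (\ref{moved}) from below.

On $\sB_2$, in the chart $\psi_\gamma$, the map $\Phi_\gamma^{-1}\Phi_\gamma'$ is a translation by a vector $p$. This vector is uniform in a cube $Q$ of side $2a$ containing the origin. Let $u=\one_{A^\gamma}\circ\psi_\gamma$ and
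$$
\mathcal D=\EE'\int_{\sB_2}|u(z+p)-u(z)|\,dz .
$$
If $v\in[-a,a]^d$, then $Q\cap(Q+v)$ has volume at least $2^{-d}|Q|$. For $p$ in this set, compare both $u(z)$ and $u(z+v)$ with $u(z+p)$. We get
$$
\int_{\sB_1}|u(z+v)-u(z)|\,dz\leq2^{d+1}\mathcal D .
$$
Cutting segments of $\sB_1$ into $\lceil2/a\rceil$ equal pieces, we obtain
$$
\iint_{\sB_1\times\sB_1}|u(z)-u(z')|\leq C\mathcal D/a .
$$

Let $p_\gamma$ be the center of $\gamma$. By Lemma \ref{size}, the gates of the layer that precede $\gamma$ send $B(p_\gamma,2b)$ into $\psi_\gamma(\sB_1)$. They preserve $m$ and send $\tilde A$ to $A^\gamma$. So the average of (\ref{moved}) is at least
$$
ca\,b^{-d}\iint_{B(p_\gamma,2b)^2}|\one_{\tilde A}(x)-\one_{\tilde A}(y)|\,dm\,dm .
$$
Any two points at distance at most $b$ lie in a common ball $B(p_\gamma,2b)$. Summing over $\gamma$ ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expansion}]
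Suppose that $\delta(\mathbf A)\leq b^d$. We test $\ell_\gamma(\be^\gamma)$ with
$$
Z=\one_{A_{n+1}}(x_{n+1})-\one_{A_{-n}}(x_{-n})=\Delta_0+R,\qquad R=\sum_{t\neq0}\Delta_t .
$$
Redrawing $\gamma$ changes the probability of each jump by at most $m(B_\gamma)$. Hence $\EE_{\be^\gamma}Z^2\leq Cnb^d$, and
\begin{equation}\label{upper}
\EE_{\be^\gamma}[I_\gamma(\Pi Z)^2]\leq Cnb^d\,\ell_\gamma(\be^\gamma).
\end{equation}

Let $E^+_\gamma$ be the event that step $0$ uses $\gamma$, and that some step $t\in[1,n]$ either uses $\gamma$ or is a jump. Define $E^-_\gamma$ in the same way with $t\in[-n,-1]$.

The probabilities of these two events do not depend on $\Phi_\gamma$. Indeed, follow the orbit forward from $x_1$ until the first step that uses $\gamma$ or is a jump. By (P1), this shows that $E_\gamma^+$ is determined by $x_1$, the noises and the other gates. Moreover $x_1$ has law $m$ and is independent of the noises. For $E^-_\gamma$ we argue backward from $x_0$. So we may compute these probabilities in the environment $\be$. By (P2) and stationarity,
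\begin{equation}\label{errors}
\sum_\gamma\PP_\be(E_\gamma^\pm)\leq N_0\big(\delta(\mathbf A)+\PP_\be(\iota\leq C_2b)\big).
\end{equation}

We have $|R|\leq2$, and $I_\gamma R=0$ outside $E^+_\gamma\cup E^-_\gamma$. Since $\Pi\Delta_0=\Delta_0$, we also have $(\Pi Z)^2\geq\frac12\Delta_0^2-\Pi(R^2)$. Therefore
$$
\EE_{\be^\gamma}[I_\gamma(\Pi Z)^2]\geq\tfrac12\PP_{\be^\gamma}(I_\gamma=1,\Delta_0\neq0)-4\PP_\be(E^+_\gamma)-4\PP_\be(E^-_\gamma).
$$
We average over the new value and sum over $\gamma$. Using (\ref{upper}), (\ref{errors}) and Lemma \ref{redraw}, we obtain
\begin{equation}\label{key}
\partial_b(\tilde A)\leq CJ^2b^d\,Y_b(\be),
\end{equation}
where
$$
Y_b(\be)=1+b^{-d}\PP_\be(\iota\leq C_2b)+n\sum_\gamma\EE'\ell_\gamma(\be^\gamma).
$$

The variable $Y_b$ does not depend on $\mathbf A$. Each $\be^\gamma$ has the same law as $\be$. So Proposition \ref{recurrence}, Lemma \ref{leverage} and (\ref{hs}) give $\EE Y_b\leq\Theta^C$. Outside a set of probability at most $J/\Theta$, we then have $Y_b\leq\Theta^{C+1}$ for all frozen scales $b$.

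For such an environment, (\ref{key}) and Lemma \ref{iso} show that $\delta(\mathbf A)\leq b^d$ implies $\mu(A_0)\leq\Theta^Cb^d$, for a new constant $C$. If $\delta(\mathbf A)\leq2^{-j_0d}$, take the smallest frozen scale $b$ with $\delta(\mathbf A)\leq b^d$. It satisfies $b^d\leq2^d\max(\delta(\mathbf A),s^d)$, and the proposition follows. If $\delta(\mathbf A)>2^{-j_0d}$, the inequality is trivial.
\end{proof}

\bigskip
{\it Proof of Step 3:} By (\ref{hs}), Proposition \ref{recurrence} and Markov's inequality, items a) and b) of Proposition \ref{main} fail with probability at most $2/\Theta$ if $A$ is large. The series $\sum_J(J+2)/\Theta$ converges. So, almost surely, a), b) and the conclusion of Proposition \ref{expansion} hold for all large $J$. It remains to deduce c).

Let $u$ have zero mean and $|u|\leq2$. Put $u_t=\cP^{n+1-t}u$ for $-n\leq t\leq n+1$. The sequence $u_t(x_t)$ is a martingale. Hence
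$$
\eta^2:=\sum_{t=-n}^n\EE_\be\big(u_{t+1}(x_{t+1})-u_t(x_t)\big)^2=\|u\|_2^2-\|\cP^{2n+1}u\|_2^2 .
$$
Let $\lambda$ be a median of $u_0$, and put $\sigma=\|u_0-\lambda\|_2$. Then $\|u_t-\lambda\|_2\leq\sigma+\eta$ for all $t$.

Let $v_t$ be the square of the positive part of $u_t-\lambda$. For $y\in[0,16]$, the sets $A_t=\{v_t>y\}$ satisfy $m(A_0)\leq1/2$. We apply Proposition \ref{expansion} to them, integrate in $y$, and use the Cauchy--Schwarz inequality:
\begin{align*}
\int v_0\,dm&\leq\Theta^C\Big(\sum_t\EE_\be|v_{t+1}(x_{t+1})-v_t(x_t)|+16s^d\Big)\\
&\leq\Theta^C\big(2\sqrt{2n+1}\,\eta(\sigma+\eta)+16s^d\big).
\end{align*}
The same bound holds for the negative part. Adding the two, we get $\sigma^2\leq\Gamma(\eta^2+s^d)$, where $\Gamma$ is a fixed power of $\Theta$.

Since $u_0$ has zero mean, $\|\cP^{2n+1}u\|_2\leq\|u_0\|_2\leq\sigma$. Therefore
$$
\|\cP^{2n+1}u\|_2^2\leq\frac{\Gamma}{1+\Gamma}\big(\|u\|_2^2+s^d\big).
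$$
The operator $\cP$ preserves the conditions on $u$, so we may iterate:
$$
\|\cP^{k(2n+1)}u\|_2^2\leq4(1+1/\Gamma)^{-k}+\Gamma s^d .
$$
For $k\geq4J\Gamma$ the right side is at most $s$, because $d\geq2$. Increasing $A$ if necessary, we obtain c). This completes the proof of Proposition \ref{main}. \hfill$\square$

\section{Open sets without exponential mixing}

To prove Theorem \ref{example}, we first show that an elliptic periodic point prevents exponential mixing.

\begin{lemma}
Let $f\in\dw$ have a point $p$ of period $q$ such that all eigenvalues of $Df^q(p)$ have modulus one. Then $f$ is not exponentially mixing.
\end{lemma}

\begin{proof}
Suppose that $f$ is exponentially mixing with rate $\lambda$. The defining estimate then also holds with Lipschitz norms. Choose $0<\chi<\lambda q/(d+1)$. In a chart centered at $p$, and for a suitable norm, there is $r_0$ such that $|f^q(z)|\leq e^\chi|z|$ whenever $|z|\leq r_0$.

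Let $\psi\geq0$ be a nonzero Lipschitz function vanishing on this ball. For small $r$, let $\varphi_r\geq0$ be supported in $\{|z|\leq r\}$, with integral at least $cr^d$ and Lipschitz norm at most $C/r$. For $t=q\lfloor\chi^{-1}\log(r_0/r)\rfloor$ we have $\varphi_r\cdot\psi\circ f^t=0$. Hence
$$
cr^d\leq|C_t(\varphi_r,\psi)|\leq Cr^{-1}e^{-\lambda t}\leq Cr^{\lambda q/\chi-1}.
$$
This is impossible as $r\to0$.
\end{proof}

Now let $\omega$ be symplectic. Cutting off a small quadratic Hamiltonian in a Darboux chart, we obtain a map with a fixed point whose eigenvalues are simple, non real and of modulus one. Such a periodic point persists under $C^1$-small symplectic perturbations. So the maps which have one form a nonempty open set, and by the lemma none of them is exponentially mixing.

For $d=2$ we use Newhouse's theorem \cite{N1}: a $C^1$-generic area preserving diffeomorphism of a closed surface is either Anosov or has a dense set of periodic points with non real eigenvalues of modulus one. Thus our open set is dense in the complement of the closure of the Anosov diffeomorphisms. This proves Theorem \ref{example}. \hfill$\square$

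\end{document}
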